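\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Hpar}{H^1_{\mathrm{par}}}
\numberwithin{equation}{section}

\title[Zariski closures of mapping class group orbits]{Zariski closures of mapping class group orbits in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the Zariski closure of the mapping class group orbit of every rank $r$ representation of a surface group, provided that the genus is at least $Cr^{12}$ for an absolute constant $C$. The orbit closure of a semisimple representation is a union of irreducible components of the variety of representations into its monodromy group with the same conjugacy classes at the punctures. This classifies the invariant subvarieties of relative character varieties, and answers a question of Litt in this range. Our proof replaces Dehn twists by actions of tori. It extends to representations that are not semisimple, for which the only further conserved quantities are Schur invariants.
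\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a connected oriented surface of genus $g$ with $n\geq 0$ punctures and fundamental group $\pi$. Suppose that $\rho:\pi\longrightarrow\GL_r(\C)$ is a representation with monodromy group $H$, i.e. $H$ is the Zariski closure of $\rho(\pi)$. Let $p_j\in\pi$ be a loop around the $j^{\text{th}}$ puncture, write $C_j$ for the $H$-conjugacy class of $\rho(p_j)$, and consider the variety
$$X(\rho)\coloneqq\{\sigma\in\operatorname{Hom}(\pi,H):\sigma(p_j)\in C_j\text{ for all }j\}.$$
The mapping classes that fix the punctures and the base point act on $X(\rho)$. We denote by $Z(\rho)\subset X(\rho)$ the Zariski closure of the orbit of $\rho$. If $g\geq r^2$, then Landesman--Litt \cite{LL} show that the conjugacy class of $\rho$ has a finite orbit only when $H$ is finite. This describes the invariant subvarieties of dimension zero in the character variety. Litt \cite[Section 6.4]{Litt} asks about those of higher dimension.

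We answer this question in large genus by describing $Z(\rho)$ for every $\rho$. Our method has a parallel in the abelianization of symplectic quotients due to Crooks--Weitsman \cite{CW}. They identify the stabilizers of all regular elements in the target of a moment map with one torus, and thereby trade a non-abelian group action for a densely defined torus action. We make a similar trade for the mapping class group. The holonomy along a simple loop takes the place of the moment map, and its stabilizer acts by regluing the surface along that loop. Wherever the holonomy is generic, $Z(\rho)$ is preserved by the resulting torus. We then find a point of $Z(\rho)$ at which the actions attached to the various loops span every direction not excluded by a conserved quantity. The flows in question are those of Goldman \cite{Goldman86}, which Jeffrey--Weitsman \cite{JW} assembled into torus actions. Their use as a substitute for Dehn twists goes back to \cite{Goldman97,GoldmanXia}.

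Two abelian examples on a closed surface show what to expect. If $H=\C^\times$, then the powers of a Dehn twist replace the holonomies $(a,b)$ of a handle with $(a,ba^k)$. These pairs are Zariski dense in $\{a\}\times\C^{\times}$ unless $a$ is a root of unity, and one finds that $Z(\rho)=X(\rho)$. If $H$ is the additive group $\C^2$, then $\rho$ is a pair of classes in $H^1(\Sigma,\C)$. Their cup product is conserved, and $Z(\rho)$ is a quadric hypersurface in $X(\rho)$. The cup product is the obstruction to lifting $\rho$ to the Heisenberg group.

\subsection{Main result}
Lifting obstructions of this kind are introduced in Definition \ref{Def: Schur} under the name of \textit{Schur invariants}. They are invariant regular maps on $X(\rho)$, attached to central extensions of $H$ by vector groups. Let $Y(\rho)\subset X(\rho)$ be their common level set through $\rho$, so that
$$Z(\rho)\subset Y(\rho)\subset X(\rho).$$
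One has $Y(\rho)=X(\rho)$ if $\rho$ is semisimple, i.e. if $H$ is reductive.

\begin{theorem*}
There is an absolute constant $C$ such that the following statements hold for all $r\geq 1$, $g\geq Cr^{12}$, and $n\geq 0$, and every representation $\rho:\pi\longrightarrow\GL_r(\C)$ with monodromy group $H$.
\begin{itemize}
\item[\textup{(i)}] If $\rho$ is semisimple, then $Z(\rho)$ is a union of irreducible components of $X(\rho)$.
\item[\textup{(ii)}] In general, $Z(\rho)$ is a union of irreducible components of $Y(\rho)$.
\item[\textup{(iii)}] If $H$ is connected, then $Z(\rho)$ is irreducible and equal to the connected component of $\rho$ in $Y(\rho)$. If $[H,H]$ is also simply connected, then $Z(\rho)=Y(\rho)$.
\end{itemize}
\end{theorem*}

In particular, \textit{every} representation with Zariski dense image in $\GL_r(\C)$ or $\operatorname{SL}_r(\C)$ has a Zariski dense orbit in its relative representation variety. Although (ii) contains (i), we prove (i) first. It needs no central extensions, and it already yields the classification of invariant subvarieties in Corollary \ref{Cor: Subvarieties}.

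Some hypothesis on the genus is necessary, as there are irreducible representations of rank exponential in $g$ with infinite image and finite orbit; see \cite{KS} and \cite[Section 1.2]{LL}. We do not expect the exponent $12$ to be optimal, and we leave the range $r^2\leq g<Cr^{12}$ open. The theorem of Landesman--Litt is an ingredient in our proof.

The existence of some Zariski dense orbit is addressed by Katzarkov--Pantev--Simpson \cite{KPS} and Banerjee \cite{Banerjee}. The ergodicity theorems of Goldman \cite{Goldman97} and Pickrell--Xia \cite{PX} concern almost every unitary representation. Individual orbits in rank two are studied in \cite{PreviteXia,BGMW,GT}. For automorphism groups of free groups of large rank and compact targets, orbit closures are described by Cantat--Dupont--Martin-Baillon \cite{CDM}; see also \cite{AG}. One may view our theorem as a counterpart, for algebraic groups, of the stable classification of surjections onto a finite group due to Livingston \cite{Livingston} and Dunfield--Thurston \cite{DT}.

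\subsection{Organization}
Section \ref{Sec: Background} collects what we need about algebraic groups, mapping classes, and representation varieties. In Section \ref{Sec: Stabilized}, we show that $Z(\rho)$ contains a representation with a trivial handle and the same monodromy group. Section \ref{Sec: Main} studies the torus actions near such representations and proves (i). Parts (ii) and (iii) occupy Section \ref{Sec: General}.

\section{Background and conventions}\label{Sec: Background}
We work over $\C$. Varieties may be reducible, and algebraic groups are linear and may be disconnected. The identity component of $G$ is denoted by $G^\circ$. Topological terms refer to the Zariski topology, except where holomorphic maps, coverings, or fundamental groups are involved.

\subsection{Regular and generic elements}\label{Sub: Regular}
Let $K$ be a connected algebraic group with Lie algebra $\mathfrak{k}$ and maximal torus $T$. The centralizer of $T$ has the form $T\times N$ for a connected unipotent group $N$ \cite[Section 12]{Borel}. Let $T_{\reg}$ consist of the elements of $T$ having the same fixed vectors in $\mathfrak{k}$ as $T$ itself. The morphism
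$$\kappa:K\times T_{\reg}\times N\longrightarrow K,\quad(k,t,\nu)\mapsto kt\nu k^{-1}$$
is smooth, because $1-\Ad_{t\nu}$ is invertible on $\mathfrak{k}/\operatorname{Lie}(T\times N)$. Its image $K_{\reg}$ is therefore open and dense.

If $x=\kappa(k,t,\nu)$, then the Jordan components of $x$ are $x_s=ktk^{-1}$ and $x_u=k\nu k^{-1}$. The only maximal torus containing $x_s$ is $T_x\coloneqq kTk^{-1}$. We set
$$\mathfrak{a}_x\coloneqq\operatorname{Lie}(T_x)+\C\log x_u.$$
Call $x$ \textit{generic} if $x_s$ generates a dense subgroup of $T_x$, i.e. if $\chi(t)\neq 1$ for every non-trivial character $\chi$ of $T$. In this case,
\begin{equation}\label{Eq: Cyclic}
\overline{\langle x\rangle}=T_x\cdot\exp(\C\log x_u).
\end{equation}
The conjugates of $\ker(\chi)\times N$ sweep out a set of dimension less than $\dim K$. The non-generic elements of $K$ thus lie in countably many proper closed subsets.

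\begin{proposition}\label{Prop: E}
Let $\mathcal{E}$ be the set of pairs $(v,x)\in\mathfrak{k}^*\times K_{\reg}$ such that $v$ vanishes on $\mathfrak{a}_x$.
\begin{itemize}
\item[\textup{(i)}] The set $\mathcal{E}$ is closed in $\mathfrak{k}^*\times K_{\reg}$.
\item[\textup{(ii)}] Suppose that a morphism $V:K\longrightarrow\mathfrak{k}^*$ satisfies $(V(x),x)\in\mathcal{E}$ for all $x\in K_{\reg}$. Then $V(1)=0$, and the bilinear form $\langle\mathrm{d}_1V(\xi),\eta\rangle$ is skew-symmetric.
\end{itemize}
\end{proposition}

\begin{proof}
The preimage of $\mathcal{E}$ under the smooth surjection $\mathrm{id}\times\kappa$ is defined by the vanishing of $v$ on $\Ad_k\operatorname{Lie}(T)$ and on $\Ad_k\log\nu$. It is therefore closed, which proves (i).

Now suppose that $x=\exp\eta$ lies in $K_{\reg}$. The nilpotent part of $\eta$ is $\log x_u$. The semisimple part is tangent to some maximal torus, which contains $x_s$ and so equals $T_x$. Hence $\eta\in\mathfrak{a}_x$. The holomorphic function $\eta\mapsto\langle V(\exp\eta),\eta\rangle$ thus vanishes on a non-empty open set, and so vanishes identically. Its linear and quadratic terms give (ii).
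\end{proof}

\subsection{Mapping classes and tuples}\label{Sub: MCG}
Let $F$ be the free group on $a_1,b_1,\ldots,a_g,b_g,p_1,\ldots,p_n$. Write $[a,b]\coloneqq aba^{-1}b^{-1}$, and set
$$c\coloneqq[a_1,b_1]\cdots[a_g,b_g]\,p_1\cdots p_n\quad\text{and}\quad e_i\coloneqq a_ib_ia_i^{-1}.$$
We identify $\pi$ with the quotient of $F$ by the relation $c=1$. Let $\Gamma=\Gamma_{g,n}$ be the group of automorphisms of $F$ that fix $c$ and the conjugacy class of each $p_j$. This is the pure mapping class group of the complement of an open disc in $\Sigma$, with the base point on the boundary. Its image in $\operatorname{Aut}(\pi)$ is the group considered in the introduction. That image contains the inner automorphisms, and the quotient by them is the pure mapping class group of $\Sigma$. The group $\Gamma_{g,0}$ surjects onto $\operatorname{Sp}_{2g}(\mathbb{Z})$ and onto the mapping class group of a once-punctured surface of genus $g$. See \cite{FM} for this background.

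One checks directly that the following substitutions define elements of $\Gamma$. Here $(a,b)$ and $(a',b')$ stand for $(a_i,b_i)$ and $(a_{i+1},b_{i+1})$, and unlisted generators are fixed.
\begin{align}
(a,b)&\mapsto(ab,b)\quad\text{and}\quad(a,b)\mapsto(a,ba),\label{Eq: Twist}\\
(a,b,a',b')&\mapsto(a',\,b',\,q^{-1}aq,\,q^{-1}bq),\quad q=[a',b'],\label{Eq: Swap}\\
(a,b,a',b')&\mapsto(aa',\,qa',\,qa'q^{-1},\,b'q^{-1}),\quad q=(a')^{-1}b,\label{Eq: Product}\\
(a_g,b_g,p_1,\ldots,p_j)&\mapsto(a_gp,\,qp,\,qp_1q^{-1},\ldots,qp_jq^{-1}),\quad p=p_1\cdots p_j,\ q=p^{-1}b_g.\label{Eq: Puncture}
\end{align}
The last two rest on the identity $[a,b]p=[ap,qp]\,qpq^{-1}$ for $q=p^{-1}b$. Note that \eqref{Eq: Product} fixes $aba^{-1}$.

A \textit{tuple of length $g$} in a group $G$ is a point $\tau\in G^{2g}$. We denote its entries by $a_i,b_i$, and call the pairs $(a_i,b_i)$ its \textit{handles}. Two tuples are \textit{equivalent} if they lie in the same $\Gamma_{g,0}$-orbit, in which case they generate the same subgroup. A \textit{block} of $\tau$ is a sequence of consecutive handles. Replacing a block by an equivalent one yields an equivalent tuple. A tuple is \textit{dense in} an algebraic group $K$ if its entries generate a dense subgroup of $K$. Finally, $A(\tau)\subset G$ denotes the set of first entries of the tuples equivalent to $\tau$.

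\begin{proposition}\label{Prop: Moves}
Let $\tau$ be a tuple.
\begin{itemize}
\item[\textup{(i)}] Any subsequence of the handles of $\tau$ is the initial block of an equivalent tuple.
\item[\textup{(ii)}] There is an equivalent tuple with $e_1'=a_1$ that differs from $\tau$ only in its first handle.
\item[\textup{(iii)}] If $i\leq j$, then there is an equivalent tuple with $a_1'=a_ia_{i+1}\cdots a_j$ and $e_1'=e_i$.
\item[\textup{(iv)}] The set $A(\tau)$ contains $a_i$ and $a_ib_i$ for all $i$. If $\tau_1,\ldots,\tau_k$ are disjoint blocks of $\tau$, listed from left to right, then $A(\tau_1)\cdots A(\tau_k)\subset A(\tau)$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from \eqref{Eq: Swap}. In terms of $a$ and $e=aba^{-1}$, the substitutions \eqref{Eq: Twist} send $(a,e)$ to $(ea,e)$ and $(a,ea)$. We may therefore pass from $(a,e)$ to $(e^{-1}a,e)$ and then to $(e^{-1}a,a)$, proving (ii). For (iii), apply \eqref{Eq: Product} to the handles numbered $(j-1,j),(j-2,j-1),\ldots,(i,i+1)$ in turn, and then use (i). Part (iv) follows from (i), (iii), and \eqref{Eq: Twist}.
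\end{proof}

\subsection{Representation varieties}\label{Sub: Rep}
Let $G$ be an algebraic group with Lie algebra $\g$, and let $C_1,\ldots,C_n\subset G$ be conjugacy classes. Regard the smooth variety
$$M\coloneqq G^{2g}\times C_1\times\cdots\times C_n$$
as a set of homomorphisms $F\longrightarrow G$. The group $\Gamma$ acts on $M$ by precomposition and preserves
$$\mu:M\longrightarrow G,\quad\sigma\mapsto\sigma(c).$$
Each $\sigma\in M$ makes $\g$ and $\g^*$ into $F$-modules. A cocycle $v$ with values in one of these is \textit{parabolic} if $v(p_j)$ lies in the image of $1-\sigma(p_j)$ for all $j$. Right translation identifies $T_\sigma M$ with the space of parabolic cocycles $v:F\longrightarrow\g$, and then $\mathrm{d}_\sigma\mu(v)=v(c)$. The next statement is standard; compare \cite{Goldman84}.

\begin{proposition}\label{Prop: Rank}
The annihilator of the image of $\mathrm{d}_\sigma\mu$ is the space of $\sigma(F)$-fixed vectors in $\g^*$.
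\end{proposition}

\begin{proof}
We have $v([a,b])=(1-e)v(a)+(a-eb^{-1})v(b)$, where $e=aba^{-1}$. A functional $\zeta$ annihilates this for all $v(a)$ and $v(b)$ exactly when $\zeta\circ e=\zeta$ and $\zeta\circ ab=\zeta$. Since $ab=ea$, this means that $a$ and $b$ fix $\zeta$. Similarly, $\zeta$ annihilates every allowed value of $v(p_j)$ exactly when $p_j$ fixes $\zeta$. Now treat the factors of $c$ one at a time, from left to right.
\end{proof}

Suppose that $\mu(\sigma)=1$. Then $\ker\mathrm{d}_\sigma\mu$ is the space of parabolic cocycles $\pi\longrightarrow\g$. The coboundaries form the tangent space to the conjugation orbit of $\sigma$, and we denote the quotient by $\Hpar(\pi,\g)$. This is the image of compactly supported cohomology in $H^1(\Sigma,\g)$. Poincar\'e duality therefore gives a perfect pairing
$$\omega:\Hpar(\pi,\g^*)\times\Hpar(\pi,\g)\longrightarrow\C.$$

Take $\phi\in\Gamma$, and consider the simple loop $\gamma=\phi(a_1)$. Given $z\in G$ commuting with $\sigma(\gamma)$, define $\sigma*_\phi z\in\mu^{-1}(1)$ as follows. It sends $\phi(b_1)$ to $\sigma(\phi(b_1))z$, and agrees with $\sigma$ on the images under $\phi$ of the other generators. If $\xi\in\g$ is fixed by $\sigma(\gamma)$, let $v_{\phi,\xi}$ be the velocity of $\sigma*_\phi\exp(t\xi)$ at $t=0$. Up to sign, its class is Poincar\'e dual to the cycle $\gamma$ with coefficient $\xi$; see \cite[Section 4]{Goldman86}. Thus
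\begin{equation}\label{Eq: Duality}
\omega([u],[v_{\phi,\xi}])=\pm\langle u(\gamma),\xi\rangle
\end{equation}
for every parabolic cocycle $u:\pi\longrightarrow\g^*$.

\section{Stabilized representations}\label{Sec: Stabilized}
This section produces the points of $Z(\rho)$ near which we will work. They are defined in \ref{Sub: Definition}, and their existence is stated in \ref{Sub: Existence}. The construction has three steps, carried out in \ref{Sub: Finite}--\ref{Sub: Growth}.

\subsection{Definition and relation to handle slides}\label{Sub: Definition}
Let $\rho:\pi\longrightarrow\GL_r(\C)$ have monodromy group $H$, and assume that $g\geq 2$.

\begin{definition}
A representation $\sigma\in X(\rho)$ is \textit{stabilized} if $\sigma(a_1)=\sigma(b_1)=1$ and $\sigma(\pi)$ is dense in $H$.
\end{definition}

Let $\Lambda\subset F$ be generated by the generators other than $a_1$ and $b_1$. The following is an algebraic form of sliding one foot of the first handle over the rest of the surface.

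\begin{proposition}\label{Prop: Slides}
For each $w\in\Lambda$, there exists $\phi_w\in\Gamma$ that fixes $e_1$ and has the following effect modulo the normal closure of $b_1$: it fixes $\Lambda$ pointwise and sends $a_1$ to $a_1w$.
\end{proposition}

\begin{proof}
An automorphism fixing $e_1$ preserves the normal closure of $b_1$. The elements $w$ for which $\phi_w$ exists therefore form a subgroup $\Lambda'\subset\Lambda$. Modulo $b_1$, the substitution \eqref{Eq: Product} sends $(a_1,a_2,b_2)$ to $(a_1a_2,a_2,b_2a_2)$. Composing it with $b_2\mapsto b_2a_2^{-1}$ shows that $a_2\in\Lambda'$.

Let $\Gamma_{g-1,n}\subset\Gamma$ act on $\Lambda$, fixing $a_1$ and $b_1$. If $\psi\in\Gamma_{g-1,n}$, then $\psi\phi_w\psi^{-1}$ serves as $\phi_{\psi(w)}$. Hence $\Lambda'$ contains the $\Gamma_{g-1,n}$-orbit of $a_2$. By \eqref{Eq: Twist}, \eqref{Eq: Swap}, and \eqref{Eq: Puncture}, this orbit contains $a_i$ and $a_ib_i$ for $i\geq 2$, as well as $a_gp_1\cdots p_j$ for all $j$. These elements generate $\Lambda$.
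\end{proof}

Suppose that $\sigma\in Z(\rho)$ is stabilized. For $x\in H$, let $\sigma_x\in X(\rho)$ send $a_1$ to $x$ and agree with $\sigma$ on the other generators. We have $\sigma\circ\phi_w=\sigma_{\sigma(w)}$, and $\sigma(\Lambda)$ is dense in $H$. It follows that
\begin{equation}\label{Eq: Free handle}
\sigma_x\in Z(\rho)\quad\text{for all }x\in H.
\end{equation}

\subsection{Existence of stabilized representations}\label{Sub: Existence}
The orbit of a faithful representation contains no stabilized representations. The situation changes on passing to the closure.

\begin{theorem}\label{Thm: Stabilized}
There is an absolute constant $C\geq 4$ such that $Z(\rho)$ contains a stabilized representation whenever $g\geq Cr^{12}$.
\end{theorem}

This is the constant $C$ of the main theorem. The proof only alters the values on the handles, so it will be phrased in terms of tuples.

\subsection{Construction of stabilized representations: finite quotients}\label{Sub: Finite}
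We first move most handles into the identity component. The next argument adapts the pigeonhole argument of Dunfield--Thurston \cite[Section 6]{DT} to subgroups that need not be normal.

\begin{proposition}\label{Prop: Index}
Let $G'\subset G$ be a subgroup of finite index $k$. Every tuple in $G$ is equivalent to one whose handles lie in $G'$, with the possible exception of the last $2k$. If $G'$ is normal and $G/G'$ is cyclic, then $2k$ may be replaced by $1$.
\end{proposition}

\begin{proof}
In a tuple of length at least $k$, two of the products $1,a_1,a_1a_2,\ldots,a_1\cdots a_k$ lie in the same left coset of $G'$. Hence
\begin{equation}\label{Eq: Pigeonhole}
a_i\cdots a_j\in G'\quad\text{for some }1\leq i\leq j\leq k.
\end{equation}
Parts (iii) and (ii) of Proposition \ref{Prop: Moves} then give an equivalent tuple with $e_1\in G'$. If the length is at least $2k$, we may repeat this on the remaining handles until $e_1,\ldots,e_k\in G'$. Applying \eqref{Eq: Pigeonhole} and Proposition \ref{Prop: Moves}(iii) once more yields a first handle with $a_1,e_1\in G'$. This handle lies in $G'$, and the first assertion follows by induction on the length.

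The second assertion holds because $\operatorname{Sp}_{2g}(\mathbb{Z})$ carries any vector in $\mathbb{Z}^{2g}$ to a multiple of the last basis vector.
\end{proof}

We will use three results about finite groups.
\begin{itemize}
\item Every algebraic group has a finite subgroup that meets all of its connected components \cite[Lemme 5.11]{BS}.
\item A finite subgroup of $\GL_r(\C)$ has an abelian normal subgroup of index at most $2^{O(r^2)}$. This is a form of Jordan's theorem; Collins \cite{Collins} obtains the bound $(r+1)!$ for $r\geq 71$.
\item A non-trivial perfect finite subgroup of $\GL_r(\C)$ has a proper subgroup of index at most $c_0r^2$, where $c_0$ is an absolute constant. This is due to Nikolov--Pyber \cite{NP}.
\end{itemize}

\begin{proposition}\label{Prop: Component}
There is an integer $\ell=\ell(r)=O(r^4)$ with the following property. Every tuple in an algebraic subgroup $G\subset\GL_r(\C)$ is equivalent to one whose handles lie in $G^\circ$, with the possible exception of the last $\ell$.
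\end{proposition}

\begin{proof}
Write $G=QG^\circ$ with $Q$ finite, and let $B\subset Q$ be an abelian normal subgroup of index $2^{O(r^2)}$. Call an inclusion of groups \textit{small} if it has index at most $c_0r^2$, or is normal with finite cyclic quotient.

We claim that every group $Q'$ with $B\subsetneq Q'\subset Q$ admits a small proper inclusion $Q''\subset Q'$ with $B\subset Q''$. This is clear if $Q'/B$ is not perfect. Otherwise, choose a minimal subgroup $P$ with $PB=Q'$. Since $[P,P]B=Q'$, the group $P$ is perfect. It therefore has a proper subgroup $P'$ of index at most $c_0r^2$. By minimality, $Q''=P'B$ is a proper subgroup of $Q'$, and the claim follows.

We may thus descend from $Q$ to $B$ through $O(r^2)$ small inclusions. The group $B$ is diagonalizable and so generated by $r$ elements, and $r$ further small inclusions lead to the trivial group. Multiplying every term by $G^\circ$ gives a chain of $O(r^2)$ small inclusions from $G$ to $G^\circ$. Apply Proposition \ref{Prop: Index} to each in turn, setting aside $O(r^2)$ handles every time.
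\end{proof}

\begin{remark}
The results of \cite{Collins,NP} use the classification of finite simple groups. They serve only to make our bound polynomial. Applying Proposition \ref{Prop: Index} directly to $BG^\circ\subset G$ gives a larger bound that still depends only on $r$.
\end{remark}

\subsection{Construction of stabilized representations: dense blocks}\label{Sub: Blocks}
Consider the quantities
$$m\coloneqq r^2(\ell+1)\quad\text{and}\quad g_0\coloneqq(r^2+1)\big(\ell+(2r^4+1)m\big)=O(r^{12}).$$

\begin{proposition}\label{Prop: Blocks}
Let $\tau$ be a tuple of length $g$ in $\GL_r(\C)$.
\begin{itemize}
\item[\textup{(i)}] If $g\geq m$ and $\tau$ is dense in a connected group $K$, then $\tau$ is equivalent to a tuple whose first $m$ handles are dense in $K$.
\item[\textup{(ii)}] If $g\geq g_0$, then $\tau$ is equivalent to a tuple containing $2r^4+1$ consecutive blocks of length $m$, all dense in the same connected algebraic subgroup of $\GL_r(\C)$.
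\end{itemize}
\end{proposition}

\begin{proof}
To prove (i), let $K_i$ be the closure of the group generated by the first $i$ handles, with $K_0=\{1\}$. Suppose that $K_i\neq K$. Since $K$ is connected, there is a least $j>i$ with $\dim K_j>\dim K_i$. Then $K_{j-1}^\circ\subset K_i$. By Proposition \ref{Prop: Component}, we may replace the block of handles $i+1,\ldots,j-1$ with an equivalent block in which at most $\ell$ handles fail to lie in $K_i$. This does not change $K_j$. Move these exceptional handles and the $j^{\text{th}}$ handle so that they directly follow the first $i$ handles. At most $i+\ell+1$ initial handles are now dense in the old group $K_j$. Starting from $i=0$, we reach $K$ in at most $r^2$ such steps.

We prove (ii) in rounds, beginning with $\tau$ as the working block. At the start of a round, let $K$ be the identity component of the closure of the group generated by the working block. Use Proposition \ref{Prop: Component} and set aside at most $\ell$ handles, so that the working block lies in $K$. As long as it is dense in $K$, use (i) to split off an initial block of length $m$ that is dense in $K$. We are done if this succeeds $2r^4+1$ times. Otherwise, the remaining block generates a group whose closure has dimension less than $\dim K$, and we begin a new round with it. There are at most $r^2+1$ rounds, and each uses at most $\ell+(2r^4+1)m$ handles.
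\end{proof}

\subsection{Construction of stabilized representations: growth}\label{Sub: Growth}
We now show that products of the sets $A(\tau)$ grow in dimension. The input is the following theorem of Landesman--Litt \cite[Theorem 1.2.1]{LL}. Consider a representation into $\GL_r(\C)$ of the fundamental group of a surface of genus $m$ with any number of punctures. If its conjugacy class has a finite mapping class group orbit and $r<\sqrt{m+1}$, then its image is finite.

\begin{proposition}\label{Prop: Infinite}
Let $\tau$ be a tuple of length $m$ that is dense in a connected group $K\subset\GL_r(\C)$. If $J\subsetneq K$ is a closed normal subgroup, then $A(\tau)$ has infinite image in $K/J$.
\end{proposition}

\begin{proof}
The group $K/J$ has a quotient $S$ that is $\C^\times$, $\C$, or simple of adjoint type. Put $\widehat{S}=S$ in the first two cases, and let $\widehat{S}$ be the universal cover in the third. There is a homomorphism $\widehat{S}\longrightarrow\GL_r(\C)$ with finite kernel. Indeed, the second case forces $r\geq 2$, while in the third case Levi's theorem embeds $\operatorname{Lie}(S)$ into $\operatorname{Lie}(K)$.

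Suppose that $A(\tau)$ has finite image in $S$. By Proposition \ref{Prop: Moves}(iv), the image of $\tau$ in $S^{2m}$ has a finite $\Gamma_{m,0}$-orbit. The same holds for any lift to $\widehat{S}^{2m}$, as $\widehat{S}\longrightarrow S$ is finite. We obtain a rank $r$ representation for the once-punctured surface of genus $m\geq r^2$, with finite orbit and infinite image. This contradicts the theorem just quoted.
\end{proof}

\begin{proposition}\label{Prop: Growth}
Let $K\subset\GL_r(\C)$ be connected of dimension $d\geq 1$. Suppose that $\tau$ consists of $d$ blocks $\tau_1,\ldots,\tau_d$ of length $m$, each dense in $K$. If $V\subsetneq K$ is closed and irreducible, then $$\dim\overline{V\cdot A(\tau)}>\dim V.$$
\end{proposition}

\begin{proof}
Assume the contrary. Each translate $Vx$ with $x\in A(\tau)$ is then an irreducible component of $\overline{V\cdot A(\tau)}$, so there are finitely many such translates. Define sets of translates of $V$ by
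$$\mathcal{V}_0\coloneqq\{V\}\quad\text{and}\quad\mathcal{V}_j\coloneqq\mathcal{V}_{j-1}\cup\{V'x:V'\in\mathcal{V}_{j-1},\ x\in A(\tau_j)\}.$$
These sets are finite by Proposition \ref{Prop: Moves}(iv). Let $K_j\subset K$ be the closed subgroup of elements that preserve each member of $\mathcal{V}_j$ under right translation. Since $V\neq K$, we have
$$d>\dim K_0\geq\dim K_1\geq\cdots\geq\dim K_d.$$
Hence $K_{j-1}$ and $K_j$ have the same identity component $J\neq K$ for some $j\in\{1,\ldots,d\}$.

Take $x\in A(\tau_j)$. The group $J$ preserves $V'x$ for every $V'\in\mathcal{V}_{j-1}$, so $xJx^{-1}\subset K_{j-1}$. It follows that $xJx^{-1}=J$. Since $A(\tau_j)$ generates a dense subgroup of $K$, the subgroup $J$ is normal. At the same time, the family $(V'x)_{V'\in\mathcal{V}_{j-1}}$ takes finitely many values as $x$ ranges over $A(\tau_j)$. This means that $A(\tau_j)$ lies in finitely many cosets $K_{j-1}x$. It thus has finite image in $K/J$, contradicting Proposition \ref{Prop: Infinite}.
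\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: Stabilized}]
Choose $C\geq 4$ so that $Cr^{12}\geq g_0$ for all $r$. Apply Proposition \ref{Prop: Blocks}(ii) to the handles of $\rho$, and let $K$ be the resulting connected group. Collect the $2r^4+1$ blocks into consecutive blocks $\tau,\tau',\tau''$ of lengths $r^4m,r^4m,m$.

Starting from $V=\{1\}$, apply Proposition \ref{Prop: Growth} to successive groups of $\dim K$ blocks in $\tau$. Pass each time to an irreducible component of maximal dimension. After at most $\dim K\leq r^2$ steps, Proposition \ref{Prop: Moves}(iv) shows $A(\tau)$ to be dense in $K$. The first entries of the tuples in the orbit closure of $\tau$ therefore form a dense constructible set, which contains a dense open subset $\mathcal{O}\subset K$. We similarly obtain $\mathcal{O}'$ from $\tau'$. Choose $x\in\mathcal{O}$ with $x^{-1}\in\mathcal{O}'$.

The closure of a product of two orbits is the product of their closures. Without leaving $Z(\rho)$, we may thus replace $\tau$ and $\tau'$ by tuples in $K$ with first entries $x$ and $x^{-1}$. Parts (iv) and (ii) of Proposition \ref{Prop: Moves} then let us modify the block $\tau\tau'$ so that its first handle is $(a,1)$ for some $a\in K$.

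Now apply Proposition \ref{Prop: Slides} within the block $\tau\tau'\tau''$. It allows us to multiply $a$ by any element of the group generated by $\tau''$, while changing no other entry. This group is dense in $K$, so we may arrange that $a=1$ without leaving $Z(\rho)$. The modified block $\tau\tau'\tau''$ is still dense in $K$, and nothing outside it has changed. The whole representation therefore still has dense image in $H$. Moving the trivial handle to the front makes it stabilized.
\end{proof}

\section{The orbit closure theorem}\label{Sec: Main}
We now prove the main theorem for semisimple representations. The torus actions are constructed in \ref{Sub: Torus}, and the directions that they span are computed in \ref{Sub: Span}. Neither step requires semisimplicity. The proof is completed in \ref{Sub: Proof} and applied to invariant subvarieties in \ref{Sub: Subvarieties}.

From now on, fix $\rho$ and assume that $g\geq Cr^{12}$. Use the notation of \ref{Sub: Regular} with $K=H^\circ$, and that of \ref{Sub: Rep} with $G=H$. Thus $X(\rho)=\mu^{-1}(1)$. Write $\h$ for the Lie algebra of $H$. The orbit of $\rho$ is stable under conjugation by $\rho(\pi)$, because $\Gamma$ induces all inner automorphisms of $\pi$. It follows that $Z(\rho)$ is stable under conjugation by $H$.

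\subsection{The torus of a simple loop}\label{Sub: Torus}
Fix $\phi\in\Gamma$, put $\gamma=\phi(a_1)$, and let $x_0\in K$ be generic. Choose a holomorphic section $x\mapsto(k(x),t(x),\nu(x))$ of $\kappa$ on a neighborhood $\Omega$ of $x_0$. Conjugation by $k(x)$ identifies the fixed torus $T$ with each of the tori $T_x$ for $x\in\Omega$. This is our counterpart of the universal maximal torus in \cite[Section 4.1]{CW}. It gives a holomorphic action of $T\times\C$ on
$$X_{\Omega}\coloneqq\{\sigma\in X(\rho):\sigma(\gamma)\in\Omega\},$$
defined by
\begin{equation}\label{Eq: Action}
(t,s)\cdot\sigma\coloneqq\sigma*_\phi\Big(k(x)\,t\exp\big(s\log\nu(x)\big)\,k(x)^{-1}\Big),\quad x=\sigma(\gamma).
\end{equation}
The factor $\C$ acts trivially if $H$ is reductive. The vectors tangent to the orbit through $\sigma$ are the $v_{\phi,\xi}$ with $\xi\in\mathfrak{a}_{\sigma(\gamma)}$.

\begin{proposition}\label{Prop: Torus}
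Let $P$ be a connected complex manifold, and $\psi:P\longrightarrow X_\Omega$ a holomorphic map with image in $Z(\rho)$. If $\psi(p)(\gamma)$ is generic for some $p\in P$, then $(T\times\C)\cdot\psi(P)\subset Z(\rho)$.
\end{proposition}

\begin{proof}
Suppose first that $\sigma\in Z(\rho)\cap X_\Omega$ and that $x=\sigma(\gamma)$ is generic. By \eqref{Eq: Twist}, the points $\sigma*_\phi x^k$ with $k\in\mathbb{Z}$ lie in the $\Gamma$-orbit of $\sigma$; they are its images under the powers of the Dehn twist along $\gamma$. Hence $\sigma*_\phi z\in Z(\rho)$ for all $z\in\overline{\langle x\rangle}$. By \eqref{Eq: Cyclic}, this says that $(T\times\C)\cdot\sigma\subset Z(\rho)$.

For each non-trivial character $\chi$ of $T$, the holomorphic function $p\mapsto\chi(t(\psi(p)(\gamma)))-1$ is not identically zero. Baire's theorem shows that $\psi(p)(\gamma)$ is generic for all $p$ in a dense subset of $P$. The result follows by continuity.
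\end{proof}

\subsection{The span of the torus actions}\label{Sub: Span}
Theorem \ref{Thm: Stabilized} provides a stabilized representation $\sigma\in Z(\rho)$. Set $\Lambda^\circ\coloneqq\{w\in\Lambda:\sigma(w)\in K\}$, noting that $\sigma(\Lambda^\circ)$ is dense in $K$. Since $\Lambda^\circ$ is countable, we may choose $x\in K$ such that $x\sigma(w)$ is generic for every $w\in\Lambda^\circ$. We will work at the point
$$y\coloneqq\sigma_x,$$
which lies in $Z(\rho)$ by \eqref{Eq: Free handle}. Regard $\h$ and $\h^*$ as $\pi$-modules through $y$. Let $W\subset\Hpar(\pi,\h)$ be spanned by the classes $[v_{\phi,\xi}]$, where $y(\phi(a_1))$ is a generic element of $K$ and $\xi\in\mathfrak{a}_{y(\phi(a_1))}$. Write $W^\perp\subset\Hpar(\pi,\h^*)$ for its annihilator under $\omega$.

\begin{proposition}\label{Prop: Criterion}
Let $Y\subset X(\rho)$ be a closed, $\Gamma$-invariant subset containing $\rho$. If its dimension at $y$ satisfies
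$$\dim_yY\leq\dim\ker\mathrm{d}_y\mu-\dim W^\perp,$$
then $Z(\rho)$ is a union of irreducible components of $Y$.
\end{proposition}

\begin{proof}
Choose finitely many of the classes $[v_{\phi_i,\xi_i}]$, $1\leq i\leq q$, that span $W$. Each $v_{\phi_i,\xi_i}$ is the velocity at $y$ of a one-parameter subgroup $\Phi_i^t$ of an action \eqref{Eq: Action}, with $x_0=y(\phi_i(a_1))$. Proposition \ref{Prop: Torus} and induction on $i$ show that
$$(t_1,\ldots,t_i)\mapsto\Phi_i^{t_i}\cdots\Phi_1^{t_1}(y)$$
maps a small polydisc about the origin into $Z(\rho)$. Indeed, the genericity hypothesis holds at the origin in each step. Following the last of these maps with conjugation by $H$, we obtain a holomorphic germ
$$(H\times\C^q,(1,0))\longrightarrow(Z(\rho),y).$$
The image of its differential is the preimage of $W$ in $\ker\mathrm{d}_y\mu$. As $\omega$ is perfect, this preimage has dimension $\dim\ker\mathrm{d}_y\mu-\dim W^\perp$. Hence $\dim_yZ(\rho)\geq\dim_yY$, and some irreducible component of $Z(\rho)$ is an irreducible component of $Y$.

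It remains to observe that $\Gamma$ permutes the irreducible components of $Z(\rho)$ transitively. The translates of a component containing $\rho$ form a closed set containing the orbit of $\rho$, and so they exhaust $Z(\rho)$.
\end{proof}

An \textit{algebraic cocycle} is a morphism $U:H\longrightarrow\h^*$ satisfying $U(hh')=U(h)+hU(h')$. It determines the bilinear form $B_U(\xi,\eta)\coloneqq\langle\mathrm{d}_1U(\xi),\eta\rangle$ on $\h$.

\begin{proposition}\label{Prop: Orthogonal}
Let $u:\pi\longrightarrow\h^*$ be a parabolic cocycle with $[u]\in W^\perp$. Then $u=U\circ y$ for a unique algebraic cocycle $U$, and $B_U$ is skew-symmetric.
\end{proposition}

\begin{proof}
Consider the homomorphism
$$\theta\coloneqq(u,y):F\longrightarrow\h^*\rtimes H.$$
By \eqref{Eq: Duality}, we have $\theta(\gamma)\in\mathcal{E}$ whenever $\gamma$ lies in the $\Gamma$-orbit of $a_1$ and $y(\gamma)$ is generic. For $w\in\Lambda^\circ$, this applies to
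$$\gamma_w\coloneqq\phi_w(a_1)\quad\text{and}\quad\phi_w(a_1b_1)=\phi_w(e_1a_1)=e_1\gamma_w,$$
as $y$ sends both to $x\sigma(w)$. Since $y(e_1)=1$, we have $u(e_1\gamma_w)-u(\gamma_w)=u(e_1)$. Thus $(u(e_1),x\sigma(w))\in\mathcal{E}$ for all $w\in\Lambda^\circ$. The elements $x\sigma(w)$ are dense in $K$, so Proposition \ref{Prop: E}, applied to a constant map, gives $u(e_1)=0$. It follows that $\theta$ kills the normal closure of $b_1$. Hence
$$\theta(a_1)\theta(w)=\theta(\gamma_w)\in\mathcal{E}\quad\text{for all }w\in\Lambda^\circ.$$

Let $\mathcal{G}$ be the closure of $\theta(\Lambda)$. This algebraic group surjects onto $H$, and its part $\mathcal{G}_K$ over $K$ is the closure of $\theta(\Lambda^\circ)$. By Proposition \ref{Prop: E}(i), every point of the coset $\theta(a_1)\mathcal{G}_K$ that lies over $K_{\reg}$ belongs to $\mathcal{E}$.

The kernel $\mathcal{G}\cap\h^*$ is an $H$-stable linear subspace, and the fibers of $\theta(a_1)\mathcal{G}_K\longrightarrow K$ are translates of it. Its elements therefore vanish on $\mathfrak{a}_{x'}$ for all $x'\in K_{\reg}$, and are zero by Proposition \ref{Prop: E}(ii). So $\mathcal{G}\longrightarrow H$ is an isomorphism, and $\mathcal{G}$ is the graph of an algebraic cocycle $U$. In particular, $u=U\circ y$ on $\Lambda$.

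The coset $\theta(a_1)\mathcal{G}_K$ is now the graph of the map
$$V:K\longrightarrow\h^*,\quad V(x')=u(a_1)+xU(x^{-1}x')=u(a_1)-U(x)+U(x').$$
Proposition \ref{Prop: E}(ii) shows that $u(a_1)=U(x)$ and that $B_U$ is skew-symmetric. We also have $u(b_1)=0=U(y(b_1))$. The cocycles $u$ and $U\circ y$ thus agree on all generators. Uniqueness holds because $y$ has dense image.
\end{proof}

\subsection{Proof of the orbit closure theorem}\label{Sub: Proof}
We can now establish Part (i) of the main theorem.

\begin{theorem}\label{Thm: Semisimple}
If $g\geq Cr^{12}$ and $\rho$ is semisimple, then $Z(\rho)$ is a union of irreducible components of $X(\rho)$.
\end{theorem}

\begin{proof}
The group $H$ is reductive, so every algebraic cocycle on it is a coboundary. Proposition \ref{Prop: Orthogonal} gives $W^\perp=0$. Since $\dim_yX(\rho)\leq\dim\ker\mathrm{d}_y\mu$, Proposition \ref{Prop: Criterion} applies with $Y=X(\rho)$.
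\end{proof}

\subsection{Invariant subvarieties}\label{Sub: Subvarieties}
Let $\mathcal{M}\coloneqq\operatorname{Hom}(\pi,\GL_r(\C))/\!/\GL_r(\C)$ be the character variety. Take a reductive subgroup $G\subset\GL_r(\C)$, conjugacy classes $C_1,\ldots,C_n\subset G$, and an irreducible component of
$$\{\sigma\in\operatorname{Hom}(\pi,G):\sigma(p_j)\in C_j\text{ for all }j\}.$$
We call the closure of the image of this component in $\mathcal{M}$ a \textit{special subvariety}.

\begin{corollary}\label{Cor: Subvarieties}
Assume that $g\geq Cr^{12}$. Let $S\subset\mathcal{M}$ be a closed irreducible subvariety on which the characteristic polynomials of $p_1,\ldots,p_n$ are constant. Then $S$ is preserved by a finite-index subgroup of the mapping class group if and only if it is special.
\end{corollary}

\begin{proof}
Special subvarieties have finite orbits, as $\Gamma$ permutes the finitely many components in their definition. Conversely, suppose that $S$ has finitely many translates under $\Gamma$, with union $\widehat{S}$. Every point of $S$ comes from a semisimple representation. By Theorem \ref{Thm: Semisimple}, it lies on a special subvariety contained in $\widehat{S}$.

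There are only countably many special subvarieties with the given characteristic polynomials. Indeed, a reductive subgroup of $\GL_r(\C)$ is conjugate to the closure of a compact subgroup of $\operatorname{U}(r)$, and the latter form countably many conjugacy classes \cite{Palais}. Each reductive subgroup has finitely many conjugacy classes with a given characteristic polynomial \cite{Richardson}.

An irreducible complex variety is not a countable union of proper closed subsets. Hence $S\subset S'\subset\widehat{S}$ for a single special subvariety $S'$. As $S'$ is irreducible and $\dim\widehat{S}=\dim S$, we conclude that $S=S'$.
\end{proof}

\section{Generalization to arbitrary monodromy groups}\label{Sec: General}
If $H$ is not reductive, then $W^\perp$ can be non-zero. We introduce the corresponding conserved quantities in \ref{Sub: Schur}, and show in \ref{Sub: General} that they account for all of $W^\perp$. Connected monodromy groups are treated in \ref{Sub: Connected}. The notation of Section \ref{Sec: Main} remains in force.

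\subsection{Schur invariants}\label{Sub: Schur}
An \textit{admissible extension} is a central extension of algebraic groups
$$1\longrightarrow E\longrightarrow\widetilde{H}\longrightarrow H\longrightarrow 1$$
with $E$ a vector group, together with conjugacy classes $\widetilde{C}_j\subset\widetilde{H}$ that map bijectively, and hence isomorphically, onto the classes $C_j$. Fiber products over $H$ of admissible extensions are again admissible.

Given $\sigma\in M$, choose a lift $\widetilde{\sigma}:F\longrightarrow\widetilde{H}$ with $\widetilde{\sigma}(p_j)\in\widetilde{C}_j$ for all $j$. Commutators do not depend on the choice of lifts, so we obtain a morphism
$$\widetilde{\mu}:M\longrightarrow\widetilde{H},\quad\sigma\mapsto\widetilde{\sigma}(c).$$
It is $\Gamma$-invariant, since $\widetilde{\sigma}\circ\phi$ is such a lift of $\sigma\circ\phi$ for each $\phi\in\Gamma$.

\begin{definition}\label{Def: Schur}
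The \textit{Schur invariant} of an admissible extension is the restriction $\widetilde{\mu}:X(\rho)\longrightarrow E$. We denote by $Y(\rho)$ the set of points of $X(\rho)$ at which every Schur invariant has the same value as at $\rho$.
\end{definition}

The set $Y(\rho)$ is closed and $\Gamma$-invariant. If $H$ is reductive, then every such extension splits and every Schur invariant is constant.

The next result is an algebraic form of Souriau's correspondence between skew-symmetric cocycles and central extensions \cite{Souriau}.

\begin{proposition}\label{Prop: Extension}
For each class in $W^\perp$, there exist an admissible extension $\widetilde{H}$ with $E=\C$ and a functional $\lambda\in\operatorname{Lie}(\widetilde{H})^*$ with the following properties. The restriction of $\lambda$ to $\C$ is the identity, and the cocycle $\gamma\mapsto\lambda-y(\gamma)\lambda\in\h^*$ represents the given class.
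\end{proposition}

\begin{proof}
Write $H=L\ltimes R$, with $L$ reductive and $R$ the unipotent radical \cite{Mostow}. By Proposition \ref{Prop: Orthogonal}, every representative of our class has the form $U\circ y$ with $B\coloneqq B_U$ skew-symmetric. After subtracting a coboundary, we may assume that $U$ vanishes on $L$. Then $B$ vanishes when either argument lies in $\operatorname{Lie}(L)$. It is also $L$-invariant, since $U(lhl^{-1})=lU(h)$ for $l\in L$.

Differentiating the cocycle identity gives
$$B([\xi,\eta],\zeta)=B(\xi,[\eta,\zeta])-B(\eta,[\xi,\zeta]).$$
Since $B$ is skew-symmetric, this says that $B$ is a Lie algebra $2$-cocycle. Its restriction to $\operatorname{Lie}(R)$ defines a nilpotent central extension $\operatorname{Lie}(R)\oplus\C$, on which $L$ acts by automorphisms fixing $\C$. Let $\widetilde{R}$ be the corresponding unipotent group, and set $\widetilde{H}\coloneqq L\ltimes\widetilde{R}$. Its Lie algebra is $\h\oplus\C$, with bracket
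$$[(\xi,s),(\eta,t)]=([\xi,\eta],B(\xi,\eta)).$$
Let $\lambda$ be the projection to $\C$. The algebraic cocycle $h\mapsto\lambda-h\lambda$ vanishes on $L$ and has the same differential at $1$ as $U$. Since $H=H^\circ L$, it equals $U$.

It remains to check admissibility. Put $p=y(p_j)$, and choose a lift $\widetilde{p}$. As $U\circ y$ is parabolic, we have $\lambda-p\lambda=\zeta-p\zeta$ for some $\zeta\in\h^*$. The functional $\lambda-\zeta$ is thus fixed by $p$, and is non-zero on $\C$. Consider the homomorphism $h\mapsto[\widetilde{h},\widetilde{p}]$ from the centralizer of $p$ in $H$ to $\C$. Its differential takes values in the image of $1-\Ad_{\widetilde{p}}$, which $\lambda-\zeta$ annihilates. The differential is therefore zero. The homomorphism then has finite image in $\C$, and so is trivial. This means that the conjugacy class of $\widetilde{p}$ maps bijectively onto $C_j$.
\end{proof}

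\subsection{A more general orbit closure theorem}\label{Sub: General}
Part (ii) of the main theorem now follows from a dimension count.

\begin{theorem}\label{Thm: General}
If $g\geq Cr^{12}$, then $Z(\rho)$ is a union of irreducible components of $Y(\rho)$.
\end{theorem}

\begin{proof}
Choose a basis $[u_1],\ldots,[u_k]$ of $W^\perp$. Let $\widetilde{H}$ be the fiber product of the extensions supplied by Proposition \ref{Prop: Extension}. Then
$$\operatorname{Lie}(\widetilde{H})^*=\h^*\oplus\C\lambda_1\oplus\cdots\oplus\C\lambda_k,$$
where $\gamma\mapsto\lambda_i-y(\gamma)\lambda_i$ represents $[u_i]$. If $\zeta+\sum_it_i\lambda_i$ is fixed by $y(\pi)$ for some $\zeta\in\h^*$, then $\sum_it_i[u_i]=0$ and all $t_i$ vanish. So $y(\pi)$ has the same fixed vectors in $\operatorname{Lie}(\widetilde{H})^*$ as in $\h^*$. Applying Proposition \ref{Prop: Rank} to both $H$ and $\widetilde{H}$, we find that
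$$\operatorname{rank}\mathrm{d}_y\widetilde{\mu}=\operatorname{rank}\mathrm{d}_y\mu+k.$$
The set $Y(\rho)$ contains $y$ and lies in one fiber of $\widetilde{\mu}$. Hence
$$\dim_yY(\rho)\leq\dim\ker\mathrm{d}_y\widetilde{\mu}=\dim\ker\mathrm{d}_y\mu-\dim W^\perp,$$
and Proposition \ref{Prop: Criterion} applies.
\end{proof}

\subsection{Connected monodromy groups}\label{Sub: Connected}
We finish by identifying the components of $Y(\rho)$ when $H$ is connected. The idea that multiplying several dominant maps to a simply connected group produces irreducible fibers comes from the theory of word maps \cite{LST,GH}. We include the argument in the form that we need.

\begin{proposition}\label{Prop: Irreducible}
In the setting of \textup{\ref{Sub: Rep}}, suppose that $G$ is connected and that $D\coloneqq[G,G]$ is simply connected of dimension $\delta$. If $g\geq 2\delta(\delta+1)$, then every non-empty fiber of $\mu:M\longrightarrow G$ is irreducible.
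\end{proposition}

\begin{proof}
The variety $M$ is irreducible, and $\mu$ takes values in a single coset of $D$. We may therefore assume that $\delta\geq 1$. Let $f_k:G^{2k}\longrightarrow D$ be the product of $k$ commutators. The closures of the images of the $f_k$ are irreducible, and they increase strictly until they reach $D$. Hence $f_\delta$ is dominant.

We claim that a general fiber of $f\coloneqq f_{2\delta}$ is irreducible. Choose a dense open set $\mathcal{O}\subset D$ over which $f_\delta$ is smooth and the components of its fibers form a finite covering $\mathcal{P}\longrightarrow\mathcal{O}$. The space $\mathcal{P}$ is connected, as $G^{2\delta}$ is irreducible. For general $z\in D$, every component of $f^{-1}(z)$ meets $f_\delta^{-1}(\mathcal{O})\times f_\delta^{-1}(\mathcal{O})$. These components then correspond to those of the pullback of $\mathcal{P}\times\mathcal{P}$ along
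$$\mathcal{O}_z\coloneqq\mathcal{O}\cap z\mathcal{O}^{-1}\longrightarrow\mathcal{O}\times\mathcal{O},\quad x\mapsto(x,x^{-1}z).$$
It suffices to show that this map is surjective on fundamental groups. Since $D$ is simply connected, $\pi_1(\mathcal{O})$ is generated by meridians around the divisorial components of $D\setminus\mathcal{O}$. For general $z$, the complements of $\mathcal{O}$ and $z\mathcal{O}^{-1}$ share no divisorial component. Each such meridian is then represented by a loop in $\mathcal{O}_z$ that is null-homotopic in $z\mathcal{O}^{-1}$. The image of $\pi_1(\mathcal{O}_z)$ thus contains $\pi_1(\mathcal{O})\times\{1\}$, and likewise $\{1\}\times\pi_1(\mathcal{O})$. This proves the claim.

Let $\mathcal{O}'\subset D$ be a dense open set over which $f$ is smooth with non-empty irreducible fibers. Write a point of $M$ as $\delta+1$ blocks $\tau_0,\ldots,\tau_\delta$ of length $2\delta$, followed by the remaining entries. Given a non-empty fiber $\mathcal{F}$ of $\mu$, let $\mathcal{F}_i\subset\mathcal{F}$ be the open subset on which $f(\tau_i)\in\mathcal{O}'$. Every component of $\mathcal{F}$ has codimension at most $\delta$ in $M$. On the other hand, the locus where $f(\tau_i)\notin\mathcal{O}'$ for all $i$ has codimension at least $\delta+1$. The union of the $\mathcal{F}_i$ is therefore dense in $\mathcal{F}$.

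On $\mathcal{F}$, the value $f(\tau_i)$ is determined by the entries outside $\tau_i$. The condition that this value lie in $\mathcal{O}'$ defines an open subset of the irreducible variety of such entries, and this subset is non-empty because $f$ is dominant. Forgetting $\tau_i$ maps $\mathcal{F}_i$ smoothly onto it with irreducible fibers. It follows that $\mathcal{F}_i$ is irreducible and meets every $\mathcal{F}_j$. Hence $\mathcal{F}$ is irreducible.
\end{proof}

Our last statement is Part (iii) of the main theorem.

\begin{theorem}
Suppose that $g\geq Cr^{12}$ and that $H$ is connected. Then $Z(\rho)$ is irreducible and equal to the connected component of $\rho$ in $Y(\rho)$. If $[H,H]$ is simply connected, then $Z(\rho)=Y(\rho)$.
\end{theorem}

\begin{proof}
Finitely many Schur invariants suffice to define $Y(\rho)$. Taking a fiber product, we have $Y(\rho)=\widetilde{\mu}^{-1}(z)$ for a single admissible extension $\widetilde{H}$ and some $z\in E$. Choose a central isogeny $H'\longrightarrow H$ with $H'$ connected and $[H',H']$ simply connected. One obtains it by covering a Levi factor of $H$ with the product of a torus and a simply connected semisimple group. Take $H'=H$ if $[H,H]$ is already simply connected.

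Set $G\coloneqq\widetilde{H}\times_HH'$, a connected central extension of $H$. Its derived group is an extension of $[H',H']$ by a vector group, and so is simply connected. The Lie algebra of this derived group is a quotient of $\bigwedge^2\h$, and so has dimension $\delta\leq r^4$. In particular, $2\delta(\delta+1)\leq 4r^8\leq g$.

Choose conjugacy classes $\widehat{C}_j\subset G$ mapping onto $\widetilde{C}_j$. Let $\widehat{\mu}:\widehat{M}\longrightarrow G$ be the map that \ref{Sub: Rep} associates to these data. The projection $\widehat{M}\longrightarrow M$ is a $\Gamma$-equivariant principal bundle, whose structure group multiplies the entries by central elements. The preimage of $Y(\rho)$ is the union of the fibers of $\widehat{\mu}$ over the finitely many lifts of $z$ to $G$. Those that are non-empty are $\Gamma$-invariant, irreducible by Proposition \ref{Prop: Irreducible}, and permuted by the structure group. Their images in $M$ are therefore closed, irreducible, and $\Gamma$-invariant, and any two are equal or disjoint.

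These images are consequently both the connected and the irreducible components of $Y(\rho)$. The one containing $\rho$ contains $Z(\rho)$, and equals $Z(\rho)$ by Theorem \ref{Thm: General}. If $H'=H$, then $z$ has only one lift and $Y(\rho)$ has only one component.
\end{proof}

\end{document}
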